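\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CL}{\mathcal{L}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CU}{\mathcal{U}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\sG}{\mathscr{G}}\newcommand{\sC}{\mathscr{C}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\be}{\mathbf{e}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\nm}{\mathrm{n}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}
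\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\ord}{\mathrm{ord}}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Goldfeld's conjecture for the Gross curves]{Goldfeld's conjecture for the Gross curves over the Hilbert class field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\equiv 7\bmod 8$ be a prime, and let $A$ be the Gross curve over the Hilbert class field $H$ of $K=\Q(\sqrt{-q})$. We prove Goldfeld's conjecture for $A/H$: the value $L(A^\chi/H,1)$ is non-zero for $100\%$ of the quadratic characters $\chi$ of $H$. Hence almost all elliptic curves over $H$ with complex multiplication by $\CO_K$ satisfy the rank part of the Birch--Swinnerton-Dyer conjecture. When $q>7$, almost none of these twists comes from a Hecke character of $K$, so elliptic units do not apply to them. In place of an Euler system we use the poles of the $2$-adic zeta functions of cyclic extensions of $H$.
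\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Fix a prime $q\equiv 7\bmod 8$ and put $K=\Q(\sqrt{-q})\subset\C$. Write $h$ for the class number of $K$, $H$ for its Hilbert class field, and $2\CO_K=\fp\fp^*$. Gross \cite{Gr1} singled out an elliptic curve $A$ over $H$ which has complex multiplication by $\CO_K$, has minimal discriminant $(-q^3)$, and is isogenous to its conjugates. Up to conjugation, every elliptic curve over $H$ with complex multiplication by $\CO_K$ is the twist $A^\chi$ of $A$ by a character $\chi\colon G_H\to\{\pm1\}$. If $\psi$ is the Hecke character of $A$, then
\[
L(A^\chi/H,s)=L(\psi\chi,s)L(\overline\psi\chi,s).
\]
Every twist therefore has root number $+1$, and Goldfeld's conjecture \cite{Go}, in its density form over $H$, predicts that $L(A^\chi/H,1)\neq0$ for almost all $\chi$.

Gross showed that $A(H)$ is finite, and Rohrlich \cite{Ro} that $L(A/H,1)\ne0$. Yang \cite{Ya} treated twists by integers which are small in terms of $q$. Coates and Li \cite{CL} for $q\equiv7\bmod 16$, and then Kezuka and Li \cite{KL} for all $q\equiv 7\bmod 8$, combined Iwasawa theory at $2$ with Zhao's induction \cite{Zh} to prove non-vanishing for an explicit family of twists by integers. Their family has about $X/\log^{3/4}X$ members up to $X$.

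All these results use the fact that $\psi\chi$ factors through the norm to $K$. So do the arguments with elliptic units of Burungale--Flach \cite{BF} and Burungale--Tian \cite{BT1}. When $h>1$, that is when $q>7$, this condition holds only for a set of $\chi$ of density zero. Choi, Kezuka and Li \cite{CKL} began the Iwasawa theory of the remaining twists, and pointed out that analytic results for them were lacking.

To state our result, define the height of $\chi$ to be the product of the norms of the primes $v\nmid 2q$ at which $\chi$ ramifies. Let $\sC(X)$ be the set of all $\chi\colon G_H\to\{\pm1\}$ of height at most $X$.

\begin{thm}\label{main}
Let $q\equiv7\bmod 8$ be a prime. There is a constant $c>0$ such that, for all large $X$ and all $\chi\in\sC(X)$ outside a subset of proportion at most
\[
\exp\bigl(-c(\log\log\log X)^{1/2}\bigr),
\]
we have $L(A^\chi/H,1)\neq0$, and both $A^\chi(H)$ and $\Sha(A^\chi/H)[2^\infty]$ are finite.
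\end{thm}

\begin{cor}\label{cor}
Order the elliptic curves over $H$ with complex multiplication by $\CO_K$ by the norm of the conductor. Then $100\%$ of them have analytic rank and Mordell--Weil rank both equal to zero.
\end{cor}

Some comments are in order. The finiteness assertions, and the shape of the error term, come from Smith's theorem \cite{Sm} on $2^\infty$-Selmer groups. What is new is the assertion about $L$-values. For $q=7$ it follows from \cite{Sm} and \cite{BT1}. For elliptic curves over $\Q$, a proof of Goldfeld's conjecture has been announced in \cite{OA}, and Burungale and Tian \cite{BT2} have given a proof of its even half by means of Kato's Euler system. For $q>7$ the field $H$ is neither totally real nor CM, and we know of no Euler system for a general twist $A^\chi$. We have found no case of Goldfeld's conjecture over such a field in the literature.

The passage from Selmer groups to $L$-values is made by the following weak converse theorem. For a character $\xi\colon G_H\to\Z_2^\times$, let $\Sel(\xi)$ be the space of classes in $H^1(H,\Q_2(\xi))$ which are unramified outside $\fp$. Let $\rho$ give the action of $G_H$ on $A_{\fp^\infty}$. Let $K_\infty$ be the $\Z_2$-extension of $K$ unramified outside $\fp$, put $H_\infty=HK_\infty$, and let $\eta$ be the quadratic character of $\Gal(H_\infty/H)$.

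\begin{thm}\label{conv}
There is a unit $j\in\Z_2^\times$, depending only on $q$, with the following property. Let $\chi$ be a quadratic character of $H$ which ramifies at some prime not dividing $2q$. If $\Sel(\xi\chi)=0$ for each of the four characters $\xi=\rho^{\pm j},\ \eta\rho^{\pm j}$, then $L(A^\chi/H,1)\neq0$.
\end{thm}

One expects that $\xi=\rho$ alone suffices. We do not prove this, and do not need it, because Smith's theorem applies to all four characters. We also note that Theorem~\ref{main} says nothing about the odd part of $\Sha$, or about a subfamily of density zero such as the twists by integers.

Here is the idea of the proof. The Eisenstein--Kronecker classes of Kings and Sprang \cite{KS} give a $\fp$-adic zeta function for every finite extension $M$ of $K$. If we allow ramification at $r$ auxiliary primes, we gain $r$ variables and $r$ trivial zeros. Because of the pole, the leading term at the trivial character has degree only $r-1$. It is therefore determined by its restrictions to the coordinate hyperplanes, and is forced to be a determinant of cup products. Inductions of this kind are familiar from work on Gross's refined class number formula; see \cite{Gr2,Da}. We take $M$ cyclic over $H$, and factor both sides over the characters of $\Gal(M/H)$. Unique factorisation of polynomials matches each analytic factor with an algebraic one, up to a Galois conjugation. This conjugation is the source of $j$, and a congruence modulo $2$ shows that $\pm j$ does not depend on $\chi$. The resulting identities give the divisibility which an Euler system would have provided. We handle auxiliary primes with an ultrafilter, as Sweeting \cite{Sw} does, and some of them are chosen by the method of Mazur and Rubin \cite{MR}.

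Section~\ref{S2} sets up the $\fp$-adic $L$-functions, and Section~\ref{S3} compares their Iwasawa invariants with those of Selmer groups. The auxiliary primes are chosen in Section~\ref{S4}, and the leading terms are computed in Section~\ref{S5}. The results above are proved in Section~\ref{S6}.

\section{Preliminaries}\label{S2}

Fix $\overline K\subset\C$ and an embedding $\overline K\to\C_2$ inducing $\fp$. Let $W$ be the ring of integers of the completed maximal unramified extension of $\Q_2=K_\fp$. Let $\Omega_\infty\CO_K$ be the period lattice of a N\'eron differential on $A$. Fix an isomorphism $\widehat{\mathbb G}_m\simeq\widehat A$ over $W$, with period $\Omega_\fp\in W^\times$. On $\fp$-power torsion it gives an isomorphism $\be\colon\Q_2/\Z_2\to\mu_{2^\infty}$.

Let $x_0\colon G_H\to\Z_2$ be a surjection cutting out $H_\infty$, and write $H_n$ for the layers of $H_\infty/H$. Put $\kappa_u=u^{x_0}$. Here $u$ is either a point of the disc $|u-1|<1$, or the element $1+T$ of $\Lambda=\Z_2[[T]]$, and we regard power series in $T$ as functions of $u$. Note that $\eta=\kappa_{-1}$. The $\fp$-adic logarithm of a non-unit of $\CO_K$ prime to $\fp$ is non-zero, so $x_0$ is non-zero on the Frobenius of every prime $v\nmid\fp$. By reciprocity, it follows that $2\in K_\fp^\times$ acts non-trivially on $K_\infty$, whereas it acts trivially on $\mu_{2^\infty}$. Hence $x_0$ and $\log\cyc$ are linearly independent on each decomposition group above $\fp$.

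Let $M/K$ be a finite extension of degree $d$, with norm $\nm$ and trace $\tr$, and put $M_\fp=M\otimes_KK_\fp$. For an integral ideal $\ff\ne(1)$ of $M$ prime to $\fp$, let $\sG_{M,\ff}$ be the ray class group modulo $\ff\fp^\infty$, and write $\sigma_\fa$ for the Artin symbol of $\fa$. A character $\xi$ of $\sG_{M,\ff}$ has \emph{weight} $k$ if $\xi(\sigma_{(\alpha)})=\nm(\alpha)^k$ for all $\alpha\equiv1\bmod\ff\fp^m$, for some $m$. It is then an algebraic Hecke character. Its restriction to $M_\fp^\times$ is $\xi_\fp\nm^{-k}$, where $\xi_\fp$ is smooth. Let $\gamma_\fp(\xi)$ be Tate's local $\gamma$-factor of $\xi_\fp$ at $s=1$, for the additive character $\be^{-1}\circ\tr$. If $M$ and $\xi_\fp$ are unramified above $\fp$, then
\[
\gamma_\fp(\xi)=\prod_{v\mid\fp}\frac{1-\xi_\fp(v)/Nv}{1-\xi_\fp(v)^{-1}}.
\]

The next proposition is the one-prime form of the measure of Kings and Sprang. It matters to us that the Euler factors above $\fp^*$ are not removed, and that the coefficients lie in $W$, so we derive it from their cohomology class.

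\begin{prop}\label{measure}
There is a constant $c_M\neq0$ and, for each $\ff$, a unique element $Z_{M,\ff}$ of $W[[\sG_{M,\ff}]][1/2]$ such that, for all $\xi$ of weight $k\geq1$,
\begin{equation}\label{interp}
\Omega_\fp^{-kd}\int\xi\,dZ_{M,\ff}=\pm c_M\,(k-1)!^d\,\gamma_\fp(\xi)\,\Omega_\infty^{-kd}L_{\ff\fp}(\xi^{-1},0).
\end{equation}
The sign depends only on $M$ and the parity of $k$. Moreover:
\begin{enumerate}
\item the denominator of $Z_{M,\ff}$ is bounded in terms of $M$ and the part of $\ff$ above $\fp^*$;
\item if $3\mid\ff$ and $\fc$ is prime to $2\ff$, then $(N\fc-\sigma_\fc)Z_{M,\ff}\in W[[\sG_{M,\ff}]]$;
\item $c_M$ is a unit if $\fp$ is unramified in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
The characters of weight $4$ are all the finite order twists of one character, so they determine a measure. This gives uniqueness.

Let $U_\ff$ be the group of units congruent to $1$ modulo $\ff$. Choose a torsion-free subgroup $U\subset U_\ff$ on which $\nm=1$, of index bounded in terms of $M$. If $3\mid\ff$ we take $U=U_\ff$. We have $U\simeq\Z^{d-1}$. Let $\fc$ be prime to $2\ff$, and let $\fa$ run over integral representatives, prime to $2\ff\fc$, of the ray classes modulo $\ff$. The group $U$ acts on $\CA=A\otimes_{\CO_K}\ff\fa^{-1}$, and
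\[
\CA(\C)=(M\otimes_K\C)/\Omega_\infty\ff\fa^{-1},\qquad M\otimes_K\C=\C^d.
\]
We use the following result of \cite[\S\S2--3]{KS}; see also \cite[\S13]{KS2}. Over the local ring of $H$ at our prime above $\fp$, there is an equivariant coherent class
\[
\mathrm{EK}\in H^{d-1}(\CA\smallsetminus\CA[\fc],U;\Omega^d)
\]
with residue $N\fc\cdot[0]-\CA[\fc]$. Let $\Omega_\infty z_0\notin\CA[\fc]$ be a torsion point, fixed by a subgroup $U'$ of finite index. If we apply $(\partial_1\cdots\partial_d)^{k-1}$ to $\mathrm{EK}$, restrict to this point, and cap with the fundamental class of $U'$, we obtain
\begin{equation}\label{EK}
\pm\frac{(k-1)!^d}{\Omega_\infty^{kd}}\Bigl(N\fc\!\!\sum_{z\in(z_0+\ff\fa^{-1})/U'}\!\!\nm(z)^{-k}-\!\!\sum_{z\in(z_0+\ff\fa^{-1}\fc^{-1})/U'}\!\!\nm(z)^{-k}\Bigr)dz_1\cdots dz_d.
\end{equation}
The sums are defined by analytic continuation when $k\le2$.

Trivialise $\Omega^d$ by a $K$-basis of $M$ which is a $\Z_2$-basis of $\CO_{M,\fp}$. This generator is $U$-invariant, and differs from $dz_1\cdots dz_d$ by the square root of the discriminant of the basis. Since $\CA[\ff\fc]$ is \'etale over $W$, the point with $z_0=1$ is defined over $W$ and does not meet $\CA[\fc]$. Its formal neighbourhood is $\widehat{\mathbb G}_m\otimes\CO_{M,\fp}$, whose functions are the $W$-valued measures on the inverse different $\fd^{-1}\subset M_\fp$. As $H^{d-1}(U,-)$ is the functor of coinvariants, $\mathrm{EK}$ restricts to a measure $\mu_\fa$ on $\fd^{-1}$, well defined on $U$-invariant functions.

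The operator $\partial_1\cdots\partial_d$ multiplies a measure by $\Omega_\fp^{-d}\nm(y)$. Evaluation at a torsion point $z\in M_\fp/\CO_{M,\fp}$ is integration against $\be(\tr\,zy)$. So let $\varphi$ be locally constant and $U$-invariant on $\fd^{-1}$, and write $\varphi(y)=\sum_z\widehat\varphi(z)\be(\tr\,zy)$. By \eqref{EK},
\[
\Omega_\fp^{-kd}\int\nm^{k-1}\varphi\,d\mu_\fa=\pm c'_M(k-1)!^d\,\Omega_\infty^{-kd}\bigl(N\fc\,E(\fa)-E(\fa\fc)\bigr),
\]
where $E(\fb)$ is the sum of $\widehat\varphi(z)\nm(z)^{-k}$ over $z\in(1+\ff\fb^{-1}\fp^{-\infty})/U$. The constant $c'_M$ is a unit when $\fp$ is unramified in $M$.

Let $\fD$ be the set of generators of $\fd^{-1}$. Define a $W$-valued measure $\nu_\fc$ on $\sG_{M,\ff}$ by
\[
\int\xi\,d\nu_\fc=\sum_\fa\xi(\sigma_\fa)^{-1}\int_\fD\xi(y)^{-1}\nm(y)^{-1}d\mu_\fa(y).
\]
If $\xi$ has weight $k$, the integrand is $\nm^{k-1}\varphi$ with $\varphi=\xi_\fp^{-1}1_\fD$. For $z\equiv1\bmod\ff$ we have $\nm(z)^k=\xi_\fp(z)\xi(\sigma_{(z)'})$, where $(z)'$ is the part of $(z)$ prime to $\fp$. The ideals $z\fa$ run over all ideals which are prime to $\ff$ and integral outside $\fp$. Hence
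\[
\sum_\fa\xi(\sigma_\fa)^{-1}E(\fa)=[U_\ff:U]\,L_{\ff\fp}(\xi^{-1},0)\sum_{z\in M_\fp^\times/\CO_{M,\fp}^\times}\widehat\varphi(z)\xi_\fp(z)^{-1}.
\]
By the local functional equation, the last sum is $\gamma_\fp(\xi)$ times a constant depending only on $M$, equal to $1$ in the unramified case. Thus $\nu_\fc$ satisfies \eqref{interp} with the extra factor $[U_\ff:U](N\fc-\xi(\sigma_\fc))$.

To remove this factor, choose $a\ge2$ such that the part of $\ff$ above $\fp^*$ divides $\fp^{*a}$. For $m\geq a$ take $\fc_m=(\alpha_m)$, with $\alpha_m\equiv1\bmod\ff\fp^m$ and $\alpha_m\equiv1+2^a\bmod\fp^{*m}$. Then $\sigma_{\fc_m}\to1$ and $N\fc_m\to(1+2^a)^d$. The integral measures $\nu_{\fc_m}$ converge on all characters of weight $4$, and hence converge weakly. Dividing their limit by $[U_\ff:U]((1+2^a)^d-1)$ gives $Z_{M,\ff}$, with properties (1)--(3).
\end{proof}

For any continuous character $\xi$ we write $Z^S_M(\xi)=\int\xi\,dZ_{M,\ff}$, where $S$ is the support of $\ff$. Comparing values in weight $4$, we see that this depends only on $S$, and that
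\begin{equation}\label{dist}
Z_M^{S\cup\{v\}}(\xi)=(1-\xi(\sigma_v)^{-1})Z_M^S(\xi)
\end{equation}
if $v\notin S$, $v\nmid\fp$ and $\xi$ is unramified at $v$. We use \eqref{dist} to define the meromorphic function $Z_M^\emptyset(\kappa_u)$ for $M\supset H$. It has at most a simple pole at $u=1$.

For a character $\theta$ of $G_H$ of finite order, let $\Sigma_\theta$ be the set of primes not dividing $\fp$ at which it ramifies. Suppose that $M/H$ is abelian and unramified at $S$, and that $\xi$ is a character of $\sG_{H,\ff}$. Then
\begin{equation}\label{artin}
Z_M^S(\xi|_{G_M})=c_{M/H}\prod_{\theta}Z_H^{S\cup\Sigma_\theta}(\theta\xi),
\end{equation}
where $\theta$ runs over the characters of $\Gal(M/H)$, and $c_{M/H}\ne0$ is independent of $S$ and $\xi$. Indeed, both sides are measures in $\xi$. They agree in weight $4$ because $L$-functions are inductive, and $\gamma$-factors are inductive up to a constant \cite[\S3]{Ta}. By \eqref{dist}, the formula also holds for $S=\emptyset$ and $\xi=\kappa_u$.

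Elliptic units enter only through the following known facts about abelian extensions of $K$. Let $X(H_\infty)$ be the Galois group of the maximal abelian $2$-extension of $H_\infty$ unramified outside $\fp$.

\begin{thm}\label{base}
\begin{enumerate}
\item Every continuous homomorphism $G_{H_n}\to\Q_2$ unramified outside $\fp$ is a multiple of $x_0$.
\item The function $(u-1)Z_H^\emptyset(\kappa_u)$ lies in $W[[T]]$, and vanishes at no root of unity of $2$-power order, including $u=1$.
\item This power series and $X(H_\infty)$ both have $\mu$-invariant zero, and they have the same $\lambda$-invariant.
\end{enumerate}
\end{thm}

Part (1) is the $\fp$-adic Leopoldt conjecture for $H_n$, proved by Brumer \cite{Br}. Part (2) follows from it and the $\fp$-adic Kronecker limit formula \cite[II.5]{dS}. Part (3) is \cite[Theorems 1.1 and 3.2, and \S4]{CKL}. To compare normalisations, note that the pseudo-measures of \cite{CKL} are built from lattice sums, which count each ideal twice, and are then halved (see the proof of Lemma 3.4 there). So by \eqref{interp} for even $k$ and Proposition~\ref{measure}(3), our function is a unit times the product of their power series $G_\fp$ over the characters of $\Gal(H/K)$.

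\section{Infinite descent over $H_\infty$ and the Iwasawa invariants}\label{S3}

Let $\chi\colon G_H\to\{\pm1\}$ be a character, and let $\Sigma\supset\Sigma_\chi$ be a non-empty finite set of primes not dividing $\fp$. Put
\[
F_{\chi,\Sigma}(u)=Z_H^\Sigma(\chi\kappa_u)\in W[[T]][1/2].
\]

Let $S$ be a further finite set of primes, disjoint from $\Sigma$ and prime to $2$. Let $G_H$ act on a discrete $\Lambda$-module $B$ through $\chi\kappa_u$. Consider the tuples $(c,(a_v)_{v\in\Sigma})$, where $c\colon G_H\to B$ is a cocycle unramified outside $\fp$, $\Sigma$ and $S$, and $c$ is the coboundary of $a_v\in B$ on a fixed decomposition group at $v$. Let $\CH_{\Sigma,S}(B)$ be the group of such tuples, modulo those coming from a single element of $B$. We can normalise one $a_v$ to be zero, so this functor is left exact. Hence
\[
\CH_{\Sigma,S}(B)=\Hom_\Lambda(Y^\chi_{\Sigma,S},B),
\]
where $Y^\chi_{\Sigma,S}$ is the Pontryagin dual of $\CH_{\Sigma,S}(\Lambda^\vee)$. Taking $B=\F_2$ shows that the number of generators of this module is bounded in terms of $\Sigma$ and $\#S$.

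The following is an instance of the argument behind Kida's formula; compare \cite{Si}.

\begin{prop}\label{kida}
The module $Y^\chi_{\Sigma,\emptyset}$ is $\Lambda$-torsion. Its characteristic power series $D_{\chi,\Sigma}$ and the series $F_{\chi,\Sigma}$ have $\mu$-invariant zero and the same $\lambda$-invariant.
\end{prop}

\begin{proof}
Let $v\notin\Sigma$ with $v\nmid\fp$. The element $1-\chi\kappa_u(\sigma_v)$ is non-zero modulo $2$. In particular $\Lambda^\vee$ has no unramified cohomology at $v$, and
\[
0\to H^0(H_v,\Lambda^\vee)\to\CH_{\Sigma\cup\{v\},\emptyset}(\Lambda^\vee)\to\CH_{\Sigma,\emptyset}(\Lambda^\vee)\to0
\]
is exact. By this and \eqref{dist}, adding $v$ to $\Sigma$ multiplies both series by that element, up to a unit. So we may assume that $\Sigma$ contains all primes dividing $3\fp^*$.

Suppose first that $\chi=1$. The primes $w$ of $H_\infty$ above $\Sigma$ are finite in number, and their residue fields have no quadratic extensions. Shapiro's lemma gives an exact sequence
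\[
0\to\Q_2/\Z_2\to\bigoplus_w\Q_2/\Z_2\to\CH_{\Sigma,\emptyset}(\Lambda^\vee)\to X(H_\infty)^\vee\to0,
\]
and the assertion follows from Theorem~\ref{base}(3) and \eqref{dist}.

It remains to show that neither series depends on $\chi$ modulo $2$, up to a unit. For $F_{\chi,\Sigma}$ this follows from Proposition~\ref{measure}(2) with $\fc$ prime, since $N\fc-\chi\kappa_u(\sigma_\fc)$ is a unit in the localisation $W[[T]]_{(2)}$. On the algebraic side, let $G$ be the Galois group of the maximal extension of $H$ unramified outside $\fp$ and $\Sigma$. We have $\CH_{\Sigma,\emptyset}(B)=H^1(C\otimes^{\mathbf L}B)$ for the perfect complex
\[
C=\mathrm{Cone}\Bigl(R\Gamma(G,\Lambda)\to\bigoplus_{v\in\Sigma}R\Gamma(H_v,\Lambda)\Bigr)[-1].
\]
Modulo the maximal ideal, $C$ has no $H^0$ because $\Sigma\neq\emptyset$, and no $H^3$ because $\Sigma$ omits the primes above $\fp$. Its Euler characteristic is $-h+h=0$. So $C$ is represented by a square matrix in degrees $1$ and $2$, and $Y^\chi_{\Sigma,\emptyset}$ is the cokernel of the transpose. The determinant modulo $2$ generates the Fitting ideal of $Y^\chi_{\Sigma,\emptyset}/2$, which is independent of $\chi$.
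\end{proof}

Until the end of Section~\ref{S5}, the letter $\chi$ denotes a quadratic character which ramifies at some odd prime. We take $\Sigma=\Sigma_\chi$ unless stated otherwise, and write $F_\chi$ and $D_\chi$.

\section{Descent with auxiliary primes}\label{S4}

Fix a non-principal ultrafilter $\CU$ on the positive integers. In this section, limits in $n$ are taken along $\CU$. Given modules $B_n$ over a complete local ring with maximal ideal $\mathfrak m$, their \emph{patched module} is $\varprojlim_m\prod_\CU B_n/\mathfrak m^m$.

An \emph{auxiliary prime} of a finite extension $M$ of $H$ is a sequence $v=(v_n)$ of primes such that $Nv_n$ tends to infinity in $\mathbb R$ and to $1$ in $\Z_2$. It comes with Frobenius elements $\phi_{v_n}$ and inertia elements $\tau_{v_n}$ in chosen decomposition groups, where $\tau_{v_n}$ maps to a fixed generator of $\Z_2(1)$. We regard $\phi_v$ and $\tau_v$ as elements of $\prod_nG_M$, and evaluate characters of $G_M$ on them by taking limits. Finite sets of auxiliary primes are understood to have distinct $n$-th terms.

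Let $\Bbbk$ be a finite extension of $\Q_2$, and let $\xi=\theta\kappa_u$ take values in $\Bbbk$, with $\theta$ of finite order. We also allow $\Bbbk=\F_2((T))$, with $\xi$ the reduction $\overline\kappa$ of $\kappa_{1+T}$. Put $\xi^*=\xi^{-1}\cyc$. By the remarks opening Section~\ref{S2}, $\xi^*$ is non-trivial on each decomposition group above $\fp$.

Let $Q$ be a finite set of auxiliary primes, and let $\pi$ be a uniformiser of $\Bbbk$. Consider the Selmer group of $(\CO_\Bbbk/\pi^m)(\xi)$ over $M$ with no condition at $\fp$ and $Q_n$, and with the conditions induced by the unramified classes of $\Bbbk(\xi)$ elsewhere. Take the ultraproduct over $n$, then the inverse limit over $m$, and tensor with $\Bbbk$. We call the result $\Sel_Q(M,\xi)$. Define $\Sel^*_Q(M,\xi)$ in the same way from $\xi^*$, with no condition at $Q_n$ and the dual conditions elsewhere. We omit $M$ when $M=H$. Note that $\Sel_\emptyset(\xi)=\Sel(\xi)$.

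For fixed $m$ these groups are finite of bounded order, so exact sequences and duality pass to the limit; see \cite[\S2]{Sw}. A prime with $\xi(\phi_v)\ne1$ has no local cohomology in the limit, and may be dropped from $Q$. Suppose that $\xi(\phi_v)=1$ for all $v\in Q$. Then a class is unramified at $v$ if and only if $c(\tau_v)=0$. Poitou--Tate duality \cite[Theorem 2.3.4]{MR} says that the images of $\Sel_Q$ and $\Sel_Q^*$ in $(\Bbbk^2)^Q$, under $c\mapsto(c(\phi_v),c(\tau_v))_v$, are orthogonal complements for the pairing
\begin{equation}\label{PT}
\sum_{v\in Q}\bigl(c(\phi_v)c^*(\tau_v)-c(\tau_v)c^*(\phi_v)\bigr).
\end{equation}
In the Greenberg--Wiles formula, the complex places cancel the primes above $\fp$, and so
\begin{equation}\label{GW}
\dim\Sel_\emptyset(M,\xi)-\dim\Sel^*_\emptyset(M,\xi)=\dim H^0(M,\Bbbk(\xi)).
\end{equation}

Put $\bG=\prod_nG_H$, and let $\bG'$ be its commutator subgroup. A patched class over $H$ is represented by a cocycle on $\bG$, obtained by taking limits of cocycles at finite level.

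\begin{lem}\label{cheb}
\begin{enumerate}
\item A non-zero class in $\Sel^*_Q(\xi)$, or in $\Sel_Q(\xi)$ with $\xi\neq1$, restricts to a non-zero homomorphism on $\bG'$.
\item Let $g\in\bG$ satisfy $\cyc(g)=1$, and let finitely many such cocycles $c$ be given. There is an auxiliary prime $v$, outside any given finite set, such that $\phi_v$ and $g$ have the same limit in $G_H$, and $c(\phi_v)=c(g)$ for each $c$.
\end{enumerate}
\end{lem}

\begin{proof}
If $c$ vanishes on $\bG'$, then $c(gg')=c(g'g)$, so $(\xi(g)-1)c(g')=(\xi(g')-1)c(g)$. Hence $c$ is a coboundary, which we may take to be integral after scaling. Its components modulo $\pi^m$ are then coboundaries for $\CU$-almost all $n$, since otherwise a sequence of counterexamples would be a counterexample in $\bG$. The same applies to $\xi^*$, and (1) follows.

For (2), use the Chebotarev theorem to choose $\phi_{v_n}$ equal to $g_n$ on a finite Galois extension of $H$. Take this extension so large that the $n$-th components of the cocycles modulo $\pi^m$, for $m\le n$, factor through it, and so that these extensions exhaust $\overline K$.
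\end{proof}

Call an auxiliary prime $v$ of $H$ \emph{split} if $\phi_v$ tends to $1$ in $G_H^{\mathrm{ab}}$. Lemma~\ref{cheb}(2) gives a split prime whenever $g\in\bG'$. The letter $P$ will always denote a finite set of split primes.

Suppose that $\xi\ne1$ and $\Sel_\emptyset(\xi)=0$. By \eqref{GW} and \eqref{PT}, the spaces $\Sel_P(\xi)$ and $\Sel_P^*(\xi)$ have bases $(c_w)_{w\in P}$ and $(c_w^*)_{w\in P}$ dual to the $\tau_v$. Pairing $c_w$ with $c_v^*$, we see that we may put
\begin{equation}\label{link}
\CL_{vw}(\xi)=c_w(\phi_v)=c_v^*(\phi_w).
\end{equation}
This does not depend on the set $P$ containing $v$ and $w$.

These numbers vary analytically. Let $Y_P$ be the patched module of the $Y^\chi_{\Sigma_\chi,P_n}$. It is finitely generated over $\Lambda$. Evaluation of cocycles defines elements $\phi_v,\tau_v\in Y_P$, and $Y_P/\langle\tau_v\rangle_{v\in P}=Y_\emptyset$. Let $\xi$ be either $\chi\kappa_u$ with $u\in\overline\Q_2$, or $\overline\kappa$. Then $\xi$ is non-trivial on the decomposition group at each prime of $\Sigma_\chi$, so that
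\begin{equation}\label{control}
\Hom_\Lambda(Y_P,\Bbbk)=\Sel_P(\xi).
\end{equation}
In particular, $\Sel_\emptyset(\chi\kappa_u)=0$ if and only if $D_\chi(u)\neq0$. Also $\Sel_\emptyset(\overline\kappa)=0$ by Proposition~\ref{kida}. It follows that $Y_P$ has rank $\#P$, and that the $\tau_v$ form a basis at every height one prime not dividing $D_\chi$. Write
\[
\phi_v=\sum_{w\in P}\CL^\chi_{vw}\,\tau_w,\qquad \CL^\chi_{vw}\in\mathrm{Frac}\,\Lambda.
\]
Then $\CL^\chi_{vw}(u)=\CL_{vw}(\chi\kappa_u)$ whenever $D_\chi(u)\ne0$. Moreover $\CL^\chi_{vw}$ lies in $\Lambda_{(2)}$, and its reduction $\CL_{vw}(\overline\kappa)$ is independent of $\chi$. Put $\CL^\chi_P=(\CL^\chi_{vw})_{v,w\in P}$.

\begin{lem}\label{core}
Let $u_1$ be a zero of $D_\chi$. There is a set $P$, disjoint from any given finite set, such that $\ord_{u_1}\det\CL_P^\chi=-\ord_{u_1}D_\chi$.
\end{lem}

\begin{proof}
Put $\xi=\chi\kappa_{u_1}$. Let $I_P\subset\Sel_P(\xi)$ and $I_P^*\subset\Sel_P^*(\xi)$ consist of the classes which vanish on all $\phi_v$ with $v\in P$. By \eqref{PT} and \eqref{GW}, these spaces have the same dimension. If it is positive, take non-zero $c\in I_P$ and $c^*\in I_P^*$. A group is not the union of two proper subgroups, so Lemma~\ref{cheb} gives a new split prime $v$ with $c(\phi_v)c^*(\phi_v)\neq0$. Pairing with $c^*$ shows that every class in $I_{P\cup\{v\}}$ vanishes on $\tau_v$. Thus $I_{P\cup\{v\}}$ is a subspace of $I_P$ which does not contain $c$.

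After finitely many steps we have $I_P=0$. By \eqref{control} and Nakayama's lemma, the $\phi_v$ then generate the localisation of $Y_P$ at $u_1$. This module has rank $\#P$, so they are a basis. Hence $(\CL_P^\chi)^{-1}$ is a presentation matrix for the localisation of $Y_\emptyset$.
\end{proof}

Write $V_Q(M)=\Sel_Q(M,1)$, with $\Bbbk=\Q_2$, and $V_Q=V_Q(H)$. For $P\subset Q$ and $x\in V_Q$, define
\[
\Delta^\chi_P(u;x)=\det\bigl(\delta_{vw}\,x(\phi_v)-x(\tau_v)\CL^\chi_{vw}(u)\bigr)_{v,w\in P}.
\]
A \emph{frame} is a pair $(P,R)$ of finite sets of auxiliary primes, with $P$ split, such that $x_0(\phi_w)\ne0$ for all $w\in R$, and the $2\#P$ linear forms
\[
y_v=x(\phi_v),\qquad t_v=x(\tau_v)\qquad(v\in P)
\]
are independent on $V_{P\cup R}$. We say that $P$ is \emph{linked} for $\chi$ if there is $w\in P$ with $\CL^\chi_{vw}\CL^\chi_{wv}\neq0$ for all other $v\in P$.

\begin{lem}\label{frame}
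\begin{enumerate}
\item Every $P$ is contained in a set which is linked for $\chi$.
\item Every $P$ is part of a frame $(P,R)$. Given $u_1$, we can arrange that $\chi\kappa_u(\phi_w)\ne1$ for all $w\in R$ and all $u=\pm u_1^i$ with $i\in\Z_2^\times$.
\item Let $(P,R)$ be a frame with $P$ linked for $\chi$. For all but finitely many $u$, the polynomial $\Delta^\chi_P(u;x)$ on $V_{P\cup R}$ is absolutely irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $u$ with $D_\chi(u)\neq0$. The classes $c_v$ and $c_v^*$ for $\chi\kappa_u$ give finitely many non-zero homomorphisms from $\bG'$ to a torsion-free group. Some element of $\bG'$ lies in none of their kernels. Add the corresponding split prime to $P$, and use \eqref{link}.

(2) The space $V_\emptyset=\Q_2x_0$ vanishes at split primes. By \eqref{PT}, there are therefore classes $c_v^*\in\Sel_P^*(1)$ dual to the $\tau_v$. Let $g_1$ be an inertia element at an odd prime with $\chi(g_1)=-1$. Let $g_2\in G_H$ satisfy $\cyc(g_2)=1$ and $x_0(g_2)\ne0$. Put $g=g_1g_2^{2^m}$, with $m$ so large that $\chi\kappa_u(g)$ is close to $-1$ for all the given $u$.

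By Lemma~\ref{cheb}(1), the vectors $(c_v^*(gg'))_{v\in P}$ with $g'\in\bG'$ span $\Q_2^P$. So we can choose $\#P$ primes $w$, attached to such elements $gg'$, for which the matrix $(c_v^*(\phi_w))$ is invertible. Let $R$ be the set of these primes. As $\Sel_\emptyset^*(1)=0$, there are $x_w\in V_{\{w\}}$ with $x_w(\tau_w)=1$. They satisfy $t_v(x_w)=0$, and $y_v(x_w)=c_v^*(\phi_w)$ by \eqref{PT}. Since the $t_v$ are independent on $V_P$, the pair $(P,R)$ is a frame.

(3) The polynomial is homogeneous of degree one in each pair $(y_v,t_v)$. A factorisation would therefore partition $P$, and separate the linking prime $w$ from some $v$. Put $(y,t)=(1,0)$ at all the other primes. What remains is a bilinear form in $(y_v,t_v)$ and $(y_w,t_w)$ with determinant $-\CL^\chi_{vw}(u)\CL^\chi_{wv}(u)$. When this is non-zero, the form is not a product.
\end{proof}

The last choice is made once, independently of $\chi$.

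\begin{lem}\label{marker}
There are a set $P_0$ and a $\Z_2$-valued class $x_*\in V_{P_0}$ such that the reduction $\overline b\in\F_2((T))$ of $b_\chi(u)=\Delta^\chi_{P_0}(u;x_*)$ is independent of $\chi$ and is not a square.
\end{lem}

\begin{proof}
Choose $v$ with $\phi_v\to1$ in $G_H$, and let $c_v,c_v^*$ be its classes for $\overline\kappa$. Take $g\in G_H$ with $x_0(g)=1$, and let $w$ be attached by Lemma~\ref{cheb}(2) to $g\tau_vg^{-1}\tau_v^{-1}$. Then $\phi_w\to1$ in $G_H$ as well. By \eqref{link},
\[
\CL_{wv}(\overline\kappa)\CL_{vw}(\overline\kappa)=(u-1)(u^{-1}-1)=T^2/(1+T),
\]
which is not a square.

For each $m$, the dual Selmer group of $\Z/2^m$ without auxiliary primes is a fixed finite group. Its classes are therefore locally trivial at $v_n$ and $w_n$ for $\CU$-almost all $n$. Duality at finite level and passage to the limit give $\Z_2$-valued classes $x_v\in V_{\{v\}}$ and $x_w\in V_{\{w\}}$ with $x_v(\tau_v)=x_w(\tau_w)=1$.

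The squares form a subfield of $\F_2((T))$. If $\CL_{vv}(\overline\kappa)$ is not a square, take $P_0=\{v\}$ and $x_*=x_v$, and similarly for $w$. If both diagonal entries are squares, take $P_0=\{v,w\}$ and $x_*=x_v+x_w$.
\end{proof}

\section{Leading terms and a main conjecture up to an automorphism}\label{S5}

Let $W^*=\varprojlim_m\prod_\CU W/2^m$. This is a complete discrete valuation ring with uniformiser $2$. Fix an ideal $\ff$ of $M$, possibly trivial, with support $\Sigma$, and a finite set $Q$ of auxiliary primes. Let $\sG_Q$ be the patched module of the maximal pro-$2$ quotients of the groups $\sG_{M,\ff Q_n}$. It is finitely generated over $\Z_2$. By Proposition~\ref{measure}(1), the measures $Z_{M,\ff Q_n}$ patch to an element $Z$ of $W^*[[\sG_Q]][1/2]$. The elements of $V_Q(M)$ are homomorphisms $\sG_Q\to\Q_2$, and we define a formal power series on $V_Q(M)$ by
\[
\CZ_M^{\Sigma,Q}(\xi;x)=\int\xi e^x\,dZ=\sum_{i\geq0}\frac1{i!}\int\xi x^i\,dZ.
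\]
The identities \eqref{dist} and \eqref{artin} are identities of measures with bounded denominators, so they remain valid for these series. We abbreviate $\CZ_M^{\emptyset,Q}(1;x)$ to $\CZ_M^Q(x)$.

Suppose that $V_\emptyset(M)=\Q_2x_0$, and choose a complement $V^0$ to this line in $V_Q(M)$. By \eqref{GW} and \eqref{PT}, $V^0$ has a basis $(x_v)_{v\in Q}$ dual to the $\tau_v$. Write $x=t_0x_0+\sum_vt_vx_v$, and put
\[
\Pi_M^Q(x)=\det\bigl(x(\phi_v)x_w(\tau_v)-x(\tau_v)x_w(\phi_v)\bigr)_{v,w\in Q}.
\]
Let $r_M$ be the residue at $t_0=0$ of $Z_M^\emptyset(e^{t_0x_0})$. We write $O(x^r)$ for terms of degree at least $r$.

\begin{prop}\label{pole}
If $Q\neq\emptyset$, then $t_0$ divides $\Pi_M^Q$, and
\[
\CZ_M^Q(x)=r_M\,\Pi_M^Q(x)/t_0+O(x^{\#Q}).
\]
\end{prop}

\begin{proof}
When $t_0=0$, the vector $(t_w)$ lies in the kernel of the matrix. This gives the divisibility. For $Q=\emptyset$ the formula holds as an identity of Laurent series, and we argue by induction. On the hyperplane $t_v=0$ we have
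\[
\CZ_M^Q=(1-e^{-x(\phi_v)})\CZ_M^{Q\smallsetminus\{v\}},\qquad \Pi_M^Q=x(\phi_v)\Pi_M^{Q\smallsetminus\{v\}}.
\]
So the terms of degree less than $\#Q$ in $\CZ_M^Q-r_M\Pi_M^Q/t_0$ vanish on each of these hyperplanes. They are divisible by $\prod_{v\in Q}t_v$, and are therefore zero.
\end{proof}

Now return to $H$. For a set $P$, and a set $R$ of auxiliary primes with $x_0(\phi_w)\neq0$, put
\[
\CF^\chi_{P,R}(u;x)=\CZ_H^{\Sigma_\chi,P\cup R}(\chi\kappa_u;x),\qquad
F_\chi^R(u)=F_\chi(u)\prod_{w\in R}\bigl(1-\chi\kappa_u(\phi_w)^{-1}\bigr).
\]
The coefficients of the first series lie in $W^*[[T]][1/2]$. We shall study the relation
\begin{equation}\label{rel}
\CF^\chi_{P,R}(u;x)=F_\chi^R(u)\,\Delta_P^\chi(u';x)+O(x^{\#P+1})\qquad\text{on }V_{P\cup R}.
\end{equation}
If it holds for a frame $(P,R)$ and $F_\chi^R(u)\neq0$, then it holds for all $P'\subset P$ and $R'\subset R$, with the same $u$ and $u'$. To see this, first restrict to $V_{P'\cup R}$ and use \eqref{dist} to cancel the non-zero forms $y_v$ with $v\in P\smallsetminus P'$. Then restrict to $V_{P'\cup R'}$ and cancel the Euler factors at $R\smallsetminus R'$.

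\begin{prop}\label{torsion}
Let $(P,R)$ be a frame with $P$ linked for $\chi$. For every large $m$ there is an odd integer $j_m$ such that \eqref{rel} holds with $u=\zeta$ and $u'=\zeta^{j_m}$, for all roots of unity $\zeta$ of order $2^m$.
\end{prop}

\begin{proof}
Take $m\geq2$ so large that, for all $\zeta$ of order $2^m$, we have $F_\chi^R(\zeta)D_\chi(\zeta)\neq0$ and $\Delta^\chi_P(\zeta;x)$ is absolutely irreducible. Let $M$ be the cyclic extension of $H$ cut out by $\chi\kappa_\zeta$. Its faithful characters are the $\chi\kappa_\zeta$ with $\zeta$ of order $2^m$, and its subfield of index two is $M'=H_{m-1}$. By Theorem~\ref{base}(1) and \eqref{control}, both $V_\emptyset(M)$ and $V_\emptyset(M')$ are spanned by $x_0$. By Theorem~\ref{base}(2) and \eqref{artin}, both $r_M$ and $r_{M'}$ are non-zero.

Write $Q$ for $P\cup R$, and also for the sets of auxiliary primes above it. Below, $\doteq$ means equality up to a non-zero constant, $x$ lies in $V_Q$, and products run over the $\zeta$ of order $2^m$. By \eqref{artin},
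\begin{equation}\label{fac1}
\CZ_M^Q(x)\doteq\CZ_{M'}^Q(x)\prod_\zeta\CF^\chi_{P,R}(\zeta;x).
\end{equation}

Choose $V^0\subset V_Q(M)$ stable under $\Gal(M/H)$, and use its $\Gal(M/M')$-invariants for $M'$. The form $t_0$ on $V_Q$ is then the same for both fields, and is non-zero. By definition, $\Pi_M^Q(x)$ is the determinant of the local cup product map
\[
x'\longmapsto\bigl(x(\phi_v)x'(\tau_v)-x(\tau_v)x'(\phi_v)\bigr)_v
\]
on $V^0$, relative to the isomorphism $x'\mapsto(x'(\tau_v))_v$. Since $x$ comes from $H$, both maps are equivariant, and the determinant is a product over eigenspaces. The non-faithful characters contribute $\Pi_{M'}^Q(x)$, up to local degrees. Restriction identifies the other eigenspaces with the spaces $\Sel_Q(\chi\kappa_\zeta)$. These equal $\Sel_P(\chi\kappa_\zeta)$, because $\chi\kappa_\zeta(\phi_w)\neq1$ for $w\in R$. In the basis $(c_w)$, such a space contributes $\Delta^\chi_P(\zeta;x)$. Thus
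\begin{equation}\label{fac2}
\Pi_M^Q(x)\doteq\Pi_{M'}^Q(x)\prod_\zeta\Delta^\chi_P(\zeta;x).
\end{equation}
The polynomial $\Pi_{M'}^Q$ is not zero on $V_Q$. Indeed, on $V_R$ it equals $\Pi_{M'}^R\prod_{v\in P}y_v^{[M':H]}$. Each $y_v$ is non-zero on $V_R$, and $\Pi_{M'}^R(x_0)\neq0$.

Let $\ell_\zeta$ be the lowest non-zero homogeneous part of $\CF^\chi_{P,R}(\zeta;x)$. Proposition~\ref{pole}, together with \eqref{fac1} and \eqref{fac2}, gives
\[
\prod_\zeta\ell_\zeta(x)\doteq\prod_\zeta\Delta^\chi_P(\zeta;x).
\]
By \eqref{dist}, the restriction of $\CF^\chi_{P,R}(\zeta;x)$ to $V_R$ begins with the non-zero term $F_\chi^R(\zeta)\prod_{v\in P}y_v$. So each $\ell_\zeta$ has degree at most $\#P$, and hence exactly $\#P$. By unique factorisation, $\ell_\zeta\doteq\Delta^\chi_P(\zeta^{j_m};x)$ for some odd $j_m$. Restriction to $V_R$ shows that the constant is $F_\chi^R(\zeta)$. Finally, all the $\zeta$ are conjugate over $W^*[1/2]$, so one $j_m$ serves for all of them.
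\end{proof}

\begin{prop}\label{family}
There is $j\in\Z_2^\times$, depending only on $q$, with the following property. Let $(P,R)$ be a frame such that $P\supset P_0$ and $P$ is linked for $\chi$. Then \eqref{rel} holds identically in $u$, with $u'=\pm u^{\pm j}$ for some choice of the two signs.
\end{prop}

\begin{proof}
Put $r=\#P_0$. Expand $\CF^\chi_{P_0,\emptyset}(u;sx_*)$ in powers of $T_1=e^s-1$, and let $F_\chi(u)a_\chi(u)$ be the coefficient of $T_1^r$. Apply Proposition~\ref{torsion} and pass to the pair $(P_0,\emptyset)$. The lower coefficients vanish at infinitely many roots of unity, so they are zero. Moreover
\begin{equation}\label{ab}
a_\chi(\zeta)=b_\chi(\zeta^{j_m})\qquad\text{for $\zeta$ of order $2^m$ and $m$ large.}
\end{equation}

We claim that $a_\chi\in W^*[[T]]_{(2)}$, and that its reduction $\overline a$ is independent of $\chi$. As the lower coefficients vanish, \eqref{dist} shows that $a_\chi$ is unchanged if we enlarge $\Sigma_\chi$ to a set $\Sigma$ in both $\CF^\chi$ and $F_\chi$. Given two characters, choose one $\Sigma$ which contains the primes above $3$ and serves for both, and a prime $\fc\notin\Sigma$ not dividing $2$. By Proposition~\ref{measure}(2),
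\[
\bigl(N\fc-\chi\kappa_u(\sigma_\fc)(1+T_1)^{x_*(\sigma_\fc)}\bigr)\,\CZ_H^{\Sigma,P_0}(\chi\kappa_u;sx_*)
\]
lies in $W^*[[T,T_1]]$, and has the same reduction for both characters. The first factor is a unit in $W^*[[T]]_{(2)}[[T_1]]$. So is $F_{\chi,\Sigma}$, by Proposition~\ref{kida}. Neither depends on the character modulo $2$, and the claim follows.

Write $a_\chi$ and $b_\chi$ as fractions with denominators prime to $2$. The $2^m$-th cyclotomic polynomial in $u$ is congruent to $T^{2^{m-1}}$ modulo $2$. So \eqref{ab} gives
\begin{equation}\label{approx}
\ord_T\bigl(\overline a(u)-\overline b(u^{j_m})\bigr)\geq2^{m-1}-O(1).
\end{equation}
Pass to a subsequence along which $j_m$ converges to some $j\in\Z_2^\times$. Then $\overline a(u)=\overline b(u^j)$.

Since $\overline b$ is not a square, its derivative is non-zero, say of order $e$. For $i,i'\in\Z_2^\times$ we have $\ord_T(u^i-u^{i'})=2^{\ord_2(i-i')}$ in $\F_2[[T]]$. Taylor's formula therefore gives
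\begin{equation}\label{taylor}
\ord_T\bigl(\overline b(u^i)-\overline b(u^{i'})\bigr)=e+2^{\ord_2(i-i')}
\end{equation}
whenever $i$ and $i'$ are distinct and close enough. In particular, the stabiliser of $\overline b$ in $\Z_2^\times$ is finite, and so lies in $\{\pm1\}$. Thus $\overline a$ and $\overline b$ determine $j$ up to sign, independently of $\chi$ and of the frame.

By \eqref{approx} and \eqref{taylor}, we have $j_m\equiv j\bmod2^{m-1}$ for all large $m$ in the subsequence. Hence $\zeta^{j_m}=\pm\zeta^j$, and one of the signs occurs infinitely often. With this sign, \eqref{rel} holds for $u'=\pm u^j$ at infinitely many points $u$. Its coefficients lie in the fraction field of $W^*[[T]]$, so it holds identically by the Weierstrass preparation theorem.
\end{proof}

\begin{thm}\label{mc}
Let $j$ be as in Proposition~\ref{family}. For every quadratic character $\chi$ of $H$ which ramifies at some odd prime, there is a choice of signs such that $F_\chi(u)$ and $D_\chi(\pm u^{\pm j})$ generate the same ideal of $W[[T]]$.
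\end{thm}

\begin{proof}
Let $u_1,\dots,u_l$ be the distinct zeros of $D_\chi$. For each $i\geq 1$, choose $P_i$ by Lemma~\ref{core}, and then a frame $(P_i,R_i)$ by Lemma~\ref{frame}(2), applied to $u_i$. We take all these sets disjoint from each other and from $P_0$. By Lemma~\ref{frame}, they are contained in one frame $(P,R)$ with $P\supset P_0$ linked for $\chi$. Proposition~\ref{family} gives \eqref{rel} for this frame, with $u'=\iota(u)=\pm u^{\pm j}$. It therefore holds for each $(P_i,R_i)$, with the same $\iota$.

Evaluate its homogeneous part of degree $\#P_i$ at a vector with $y_v=0$ and $t_v=1$ for all $v\in P_i$. We find that
\[
F_\chi^{R_i}(u)\det\CL^\chi_{P_i}(\iota(u))\in W^*[[T]][1/2].
\]
The Euler factors at $R_i$ do not vanish at $\iota^{-1}(u_i)$. So, by Lemma~\ref{core}, the order of $F_\chi$ at $\iota^{-1}(u_i)$ is at least $\ord_{u_i}D_\chi$. Since $\iota$ is an automorphism of $\Lambda$, it preserves Iwasawa invariants. Proposition~\ref{kida} now shows that $F_\chi$ and $D_\chi\circ\iota$ differ by a unit.
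\end{proof}

\section{Smith's theorem and non-vanishing of central $L$-values}\label{S6}

\begin{proof}[Proof of Theorem~\ref{conv}]
The character $\rho$ has weight $1$ and corresponds to $\psi$. Its logarithm is unramified outside $\fp$. By Theorem~\ref{base}(1), we have $\rho=\chi_0\kappa_{u_0}$, where $1\neq u_0\in1+4\Z_2$ and $\chi_0$ is a quadratic character unramified outside $2q$. The character $\chi'=\chi\chi_0$ ramifies at an odd prime.

Suppose that $L(A^\chi/H,1)=0$. This number is $|L(\overline\psi\chi,1)|^2$, and $L(\overline\psi\chi,1)=L((\psi\chi)^{-1},0)$. So \eqref{interp} gives $F_{\chi'}(u_0)=0$. By Theorem~\ref{mc}, we have $D_{\chi'}(u)=0$ for one of the points $u=\pm u_0^{\pm j}$. By \eqref{control}, $\Sel(\chi'\kappa_u)\neq0$. Finally, $\chi'\kappa_u$ is one of the characters $\rho^{\pm j}\chi$ and $\eta\rho^{\pm j}\chi$.
\end{proof}

We recall the part of Smith's result that we need \cite[Case 2.12 and Theorem 2.14]{Sm}. Let $\CN$ be a Galois module over $H$, isomorphic as a group to a power of $\Q_2/\Z_2$ and unramified outside $2q$. Give its quadratic twists divisible local conditions $W_v$ at the places dividing $2q\infty$, and fix the restrictions of $\chi$ to those places. Suppose that $\CN$ is in Smith's non-self-dual case, whose conditions we check below, that all twists are favoured, and that
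\begin{equation}\label{offset}
\sum_{v\mid2q\infty}\bigl(\dim W_{v,1}-\dim H^0(H_v,\CN[2])\bigr)=0,
\end{equation}
where $W_{v,1}$ is the inverse image of $W_v$ in $H^1(H_v,\CN[2])$. Then, for $\chi\in\sC(X)$, the sequence of $2^i$-Selmer ranks of $\CN^\chi$ is distributed as a Markov chain, up to an error $\exp(-c(\log\log\log X)^{1/2})$ in total variation. The chain moves from $r$ to the nullity of a random $r\times r$ matrix over $\F_2$. It reaches $0$ with probability one, so the Selmer group of $\CN^\chi$ is finite outside a proportion bounded by this error.

\begin{prop}\label{smith}
Let $\xi=\rho^i$ or $\eta\rho^i$, with $i\in\Z_2^\times$. There is $c>0$ such that, for large $X$, the proportion of $\chi\in\sC(X)$ with $\Sel(\xi\chi)\neq0$ is at most $\exp(-c(\log\log\log X)^{1/2})$.
\end{prop}

\begin{proof}
Take $\CN=(\Q_2/\Z_2)(\xi)$. For $v\mid\fp$, let $W_v$ be the image of $H^1(H_v,\Q_2(\xi\chi))$, and at the other places dividing $2q\infty$ let $W_v=0$. The character $\xi\chi$ has infinite order on the decomposition group of every finite prime. So the classes in $\Sel(\xi\chi)$ are locally trivial outside $\fp$. If this space is non-zero, it gives an infinite subgroup of the Selmer group of $\CN^\chi$.

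We check Smith's conditions. Since $\CN[2]=\F_2$, it has no non-trivial proper submodules or automorphisms, and all Tamagawa ratios equal $1$. So $\CN$ is uncofavoured and all twists are favoured. A universal Selmer element of $\CN$ or of its dual is a homomorphism $G_H\to\F_2$ vanishing on every cyclic subgroup, so it is zero. The connecting maps of $\CN$ and of its dual are given by $\xi$ and $\xi^{-1}\cyc$ modulo $4$. These differ because $\sqrt{-1}\notin H$, so $\CN$ has no self-dual structure.

In \eqref{offset}, each of the $h$ complex places contributes $-1$. At a finite place, $H^0(H_v,\CN^\chi)$ is finite, so the contribution is the corank of $W_v$. This is $[H_v:\Q_2]$ for $v\mid\fp$, as $\xi\chi$ and $(\xi\chi)^*$ are locally non-trivial, and it is $0$ otherwise. The sum is zero. We conclude by summing over the finitely many local restrictions of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
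Only finitely many $\chi$ are unramified outside $2q$. Apply Proposition~\ref{smith} to the four characters of Theorem~\ref{conv}, which do not depend on $\chi$. This gives $L(A^\chi/H,1)\neq0$ outside a set of the stated size, after decreasing $c$.

The corank of the $\fp^\infty$-Selmer group of $A^\chi/H$ is at most $\dim\Sel(\rho\chi)$. Apply Proposition~\ref{smith} to $\rho$, and again with $\fp$ and $\fp^*$ interchanged. Outside a set of the same kind, the $2^\infty$-Selmer group of $A^\chi/H$ is finite. Hence so are $A^\chi(H)$ and $\Sha(A^\chi/H)[2^\infty]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The curves in question are the conjugates under $\Gal(H/K)$ of the $A^\chi$. Conjugation preserves both ranks and the norm of the conductor. The ratio of the norm of the conductor of $A^\chi$ to the square of the height of $\chi$ is bounded above and below. Since $\#\sC(X)\asymp X$, the exceptional set of Theorem~\ref{main} also has density zero in the ordering by conductor.
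\end{proof}

\begin{thebibliography}{CKL}

\bibitem[Br]{Br} \textit{A.\,Brumer}, On the units of algebraic number fields, Mathematika \textbf{14} (1967), 121--124.

\bibitem[BF]{BF} \textit{A.\,Burungale} and \textit{M.\,Flach}, The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication, Camb. J. Math. \textbf{12} (2024), 357--415.

\bibitem[BT1]{BT1} \textit{A.\,Burungale} and \textit{Y.\,Tian}, A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin, arXiv:2506.03465.

\bibitem[BT2]{BT2} \textit{A.\,Burungale} and \textit{Y.\,Tian}, A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem, arXiv:2611.11566.

\bibitem[CKL]{CKL} \textit{J.\,Choi}, \textit{Y.\,Kezuka} and \textit{Y.\,Li}, Analogues of Iwasawa's $\mu=0$ conjecture and the weak Leopoldt conjecture for a non-cyclotomic $\Z_2$-extension, Asian J. Math. \textbf{23} (2019), 383--400; arXiv:1711.01697.

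\bibitem[CL]{CL} \textit{J.\,Coates} and \textit{Y.\,Li}, Non-vanishing theorems for central $L$-values of some elliptic curves with complex multiplication, Proc. Lond. Math. Soc. (3) \textbf{121} (2020), 1531--1578.

\bibitem[Da]{Da} \textit{H.\,Darmon}, Thaine's method for circular units and a conjecture of Gross, Canad. J. Math. \textbf{47} (1995), 302--317.

\bibitem[dS]{dS} \textit{E.\,de Shalit}, Iwasawa theory of elliptic curves with complex multiplication, Academic Press, 1987.

\bibitem[Go]{Go} \textit{D.\,Goldfeld}, Conjectures on elliptic curves over quadratic fields, in: Number theory, Carbondale 1979, Lecture Notes in Math. 751, Springer, 108--118.

\bibitem[Gr1]{Gr1} \textit{B.\,Gross}, Arithmetic on elliptic curves with complex multiplication, Lecture Notes in Math. 776, Springer, 1980.

\bibitem[Gr2]{Gr2} \textit{B.\,Gross}, On the values of abelian $L$-functions at $s=0$, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{35} (1988), 177--197.

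\bibitem[KL]{KL} \textit{Y.\,Kezuka} and \textit{Y.-X.\,Li}, Non-vanishing of central $L$-values of the Gross family of elliptic curves, arXiv preprint, 2023.

\bibitem[KS1]{KS} \textit{G.\,Kings} and \textit{J.\,Sprang}, Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation, Ann. of Math. (2) \textbf{202} (2025); arXiv:1912.03657.

\bibitem[KS2]{KS2} \textit{G.\,Kings} and \textit{J.\,Sprang}, $p$-adic $L$-functions for Hecke characters of totally imaginary fields, arXiv:2603.15446.

\bibitem[MR]{MR} \textit{B.\,Mazur} and \textit{K.\,Rubin}, Kolyvagin systems, Mem. Amer. Math. Soc. \textbf{168} (2004), no.\,799.

\bibitem[OA]{OA} \textit{OpenAI}, Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves, preprint, September 2026.

\bibitem[Ro]{Ro} \textit{D.\,Rohrlich}, The non-vanishing of certain Hecke $L$-functions at the center of the critical strip, Duke Math. J. \textbf{47} (1980), 223--232.

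\bibitem[Si]{Si} \textit{W.\,Sinnott}, On $p$-adic $L$-functions and the Riemann--Hurwitz genus formula, Compositio Math. \textbf{53} (1984), 3--17.

\bibitem[Sm]{Sm} \textit{A.\,Smith}, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II, arXiv:2207.05143.

\bibitem[Sw]{Sw} \textit{N.\,Sweeting}, Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms, preprint, 2022.

\bibitem[Ta]{Ta} \textit{J.\,Tate}, Number theoretic background, Proc. Sympos. Pure Math. \textbf{33}, part 2 (1979), 3--26.

\bibitem[Ya]{Ya} \textit{T.\,Yang}, Nonvanishing of central Hecke $L$-values and rank of certain elliptic curves, Compositio Math. \textbf{117} (1999), 337--359.

\bibitem[Zh]{Zh} \textit{C.\,Zhao}, A criterion for elliptic curves with lowest $2$-power in $L(1)$, Math. Proc. Cambridge Philos. Soc. \textbf{121} (1997), 385--400.

\end{thebibliography}
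\end{document}
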